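\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[a4paper,margin=0.9in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}
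\title[Scalar curvature bounds for continuous metrics]{An intrinsic characterization of scalar curvature lower bounds for continuous metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a necessary and sufficient condition, in every dimension, for a continuous Riemannian metric to be a uniform limit, on compact sets, of smooth metrics with scalar curvature at least $\kappa-o(1)$. The condition is local and involves no derivative or approximation of the metric. It is a sharp upper bound on the ground state energy of the operators $-\Delta+|v|^2-\|dv\|_1$, where $v$ ranges over maps of nonzero degree from small balls to $\R^n$. As a consequence, the quasi-local isoperimetric positive mass theorems for continuous metrics hold under an intrinsic curvature hypothesis. The main tool is a decay estimate for the $L^2$-distance of the metric from the flat ones.
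\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}
A theorem of Gromov \cite{Gro14}, reproved by Bamler \cite{Bam} with the Ricci flow, says that a lower bound on the scalar curvature survives uniform convergence of smooth metrics to a smooth limit. When the limit is only continuous, this statement can be turned into a definition. That is the setting of the quasi-local isoperimetric positive mass theorems of Antonelli--Fogagnolo--Nardulli--Pozzetta \cite{AFNP}, and of the positive mass theorem of Mazurowski--Yao \cite{MY}.

Throughout, a \emph{$C^0$-Riemannian manifold} $(M,g)$ is a smooth manifold without boundary, of dimension $n\ge2$, with a complete continuous metric. Its volume measure is $dV$, and $\kappa$ is a real number.

\begin{definition}[{cf.\ \cite[Definition 1.1]{AFNP}}]\label{def:approx}
We say that \emph{$R_g\ge\kappa$ in the approximate sense} on an open set $\Omega\subset M$ if $g$ is the locally uniform limit of smooth complete metrics $g_j$ such that $\liminf_j\inf_\Omega R_{g_j}\ge\kappa$.
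\end{definition}

This is a condition on the metrics near $g$, rather than on the geometry of $g$. Lower bounds on sectional and Ricci curvature can be read off the space itself, through triangle comparison and curvature-dimension inequalities. A counterpart for scalar curvature has been sought by Gromov \cite{Gro14,Gro17} and by Huisken; see the discussion in \cite[Sections 1.1 and 1.3]{AFNP}. In this paper we provide one for continuous metrics.

A \emph{coordinate ball} is the preimage of an open Euclidean ball under a smooth chart defined near its closure. For a locally Lipschitz map $v$ with values in $\R^n$, let $\|dv\|_1$ be the sum of the singular values of $dv$, computed with respect to $g$.

\begin{definition}[Confining maps]\label{def:confining}
A \emph{confining map} on a coordinate ball $U$ is a map $v=\chi^{-2}v_0$, where $\chi:\overline U\to[0,\infty)$ and $v_0:\overline U\to\R^n$ are Lipschitz, $\chi^{-1}(0)=\partial U$, and $v_0|_{\partial U}$ has no zeros and has nonzero degree. Its \emph{ground state energy} is
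\[
\lambda_g(v):=\inf\left\{\int_U\Big(|\nabla\phi|^2+\big(|v|^2-\|dv\|_1\big)\phi^2\Big)dV\ :\ \phi\in W^{1,2}_0(U),\ \int_U\phi^2dV=1\right\}.
\]
\end{definition}

Near $\partial U$ one has $|dv|\le C|v|^{3/2}$, so the potential is bounded below.

\begin{definition}[$R_g\ge\kappa$ in the oscillator sense]\label{def:osc}
We say that \emph{$R_g\ge\kappa$ in the oscillator sense} on $\Omega$ if
\begin{equation}\label{eq:osc}
\lambda_g(v)\le-\frac\kappa4
\end{equation}
for every confining map $v$ on every coordinate ball $U\Subset\Omega$.
\end{definition}

On flat space, if $v=\nabla F$ with $F$ convex, then $\|dv\|_1=\Delta F$ and $e^{-F}$ is a positive state of zero energy. The model case is the harmonic oscillator $F=|y|^2$. Thus \eqref{eq:osc} says that no oscillator of nonzero degree can be raised above its Euclidean level, shifted by $-\kappa/4$. Only Lipschitz calculus, volume and degree enter this condition. Our main result is the following.

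\begin{theorem}\label{thm:main}
Let $(M,g)$ be a $C^0$-Riemannian manifold of any dimension $n\ge2$, and let $\Omega\subset M$ be open. The following are equivalent.
\begin{enumerate}
\item $R_g\ge\kappa$ in the oscillator sense on $\Omega$.
\item Every point of $\Omega$ has a neighborhood on which $R_g\ge\kappa$ in the oscillator sense.
\item $R_g\ge\kappa$ in the approximate sense on every open set $\Omega'\Subset\Omega$.
\end{enumerate}
If $\Omega=M$ is closed, they are also equivalent to:
\begin{enumerate}
\item[(4)] The Ricci--DeTurck flow starting from $g$ has scalar curvature at least $\kappa$ at all positive times. In particular, $g$ is a uniform limit of smooth metrics with $R\ge\kappa$.
\end{enumerate}
\end{theorem}

The implication (3)$\Rightarrow$(1) comes from index theory. The substance of the theorem is (2)$\Rightarrow$(3): a family of scalar inequalities on small balls produces smooth metrics, although $g$ has no Sobolev regularity and no prescribed modulus of continuity. Equivalently, whenever $g$ cannot be approximated, a single confining map on a small ball witnesses the failure. No spin assumption is made on $M$.

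Theorem \ref{thm:main} gives an intrinsic hypothesis for the results of \cite{AFNP}. In dimension $3$, the quasi-local isoperimetric mass of a set $E$ with volume $|E|$ and perimeter $P(E)$ is
\[
\mathfrak m_{\rm QL}(E):=\frac2{P(E)}\Big(|E|-\frac{P(E)^{3/2}}{6\sqrt\pi}\Big).
\]

\begin{corollary}\label{cor:mass}
Let $(M,g)$ be a $3$-dimensional $C^0$-Riemannian manifold with $R_g\ge0$ in the oscillator sense outside a compact set $K$. Then every open subset of $M\setminus K$ contains a set with $\mathfrak m_{\rm QL}\ge0$. If moreover $M$ is noncompact and $C^0_{\rm loc}$-asymptotic to $\R^3$ in the sense of \cite[Definition 1.3]{AFNP}, then $M$ contains sets of arbitrarily large volume and perimeter with $\mathfrak m_{\rm QL}\ge0$, as well as isoperimetric sets of arbitrarily large and of arbitrarily small volume.
\end{corollary}

\subsection{Strategy}
The smooth metrics in Theorem \ref{thm:main} are time slices of the Ricci--DeTurck flow. We have to bound their scalar curvature $R(x,t)$ from below.

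Suppose that at scale $r$ around $x$ the metric is at $L^2$-distance $\beta(x,r)$ from a flat one. Testing \eqref{eq:osc} with nearly linear maps gives $R(x,r^2)\ge\kappa-C\beta(x,r)^2/r^2$, up to negligible terms. By itself this is useless: $\beta$ may tend to zero arbitrarily slowly, so the error may diverge.

The key point is that the quadratic term in the expansion of $\lambda_g(v)$ has a sign after averaging over the center of the oscillator. The gain coming from the norm $\|dv\|_1$ exactly cancels the worst possible second order loss. What remains is the squared distance of an explicit vector field from the space of gradients, and it controls one derivative of the metric. This leads to Theorem \ref{thm:decay}: the sum of $\beta^2/r^2$ over any number $N$ of smaller scales is bounded by $R-\kappa$ and by $\beta^2/r^2$ at the top scale, with constants independent of $N$.

If $R<\kappa$ at some point of spacetime, then $R-\kappa$ has negative average against a conjugate heat flow at all earlier times. The estimate then forces the average of $\beta^2/r^2$ to decay along a sequence of scales. The error above disappears, and we reach a contradiction.

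Since a continuous metric can be very rough merely because of its coordinates, $\beta$ is defined by minimizing over all maps. Lemma \ref{lem:chart} shows that this minimum is attained, up to a constant, by an almost isometric chart.

\subsection{Comments and comparison with related literature}

\subsubsection{Other weak notions}
Burkhardt-Guim \cite{BG} defined scalar curvature bounds for continuous metrics through the Ricci flow, and proved that on closed manifolds her notion agrees with Definition \ref{def:approx}. By Theorem \ref{thm:main} it also agrees with Definition \ref{def:osc}.

For metrics of class $C^0\cap W^{1,n}$, Lee--Litzinger--Simon \cite{LLS} showed that the distributional and the approximate notions coincide. C.~Wang and Z.~Wang \cite{WW} compare distributional bounds with volumes of small balls for metrics in $C^0\cap W^{1,2}$. In dimension $3$, under global topological and isoperimetric assumptions, Fogagnolo--Gatti--Pluda \cite{FGP} introduced a notion based on the inverse mean curvature flow. They proved that it is stable under uniform limits and agrees with the classical one for smooth metrics. We know of no earlier intrinsic condition shown to be both necessary and sufficient for arbitrary continuous metrics in every dimension.

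\subsubsection{Origin of the inequality and of the tools}
For smooth metrics, \eqref{eq:osc} follows from the index theorem of Callias \cite{Cal,BS} and the Lichnerowicz formula. This mechanism is well known. It underlies Zeidler's band estimates \cite{Zei} and the proof of Gromov's cube inequality by Wang--Xie--Yu \cite{WXY}, and the norm $\|\cdot\|_1$ plays a similar role in Brendle's work on polytopes \cite{Bre}. One may view Definition \ref{def:osc} as a diffuse form of Gromov's polyhedral condition \cite{Gro14}. The confining map replaces the polyhedron, and its blow-up replaces the mean convexity of the faces, which has no classical meaning for a continuous metric.

The quantity $\beta$ is a local version of the energy of non-Euclidean elasticity \cite{LP}. Lemma \ref{lem:chart} rests on the rigidity estimate of Friesecke--James--M\"uller \cite{FJM} and on a Lipschitz truncation in their spirit. The summation over scales is the $L^2$ case of Dorronsoro's theorem \cite{Dor}.

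\subsection{The question of small sets}
It is asked in \cite[Section 1.1]{AFNP} whether the existence of arbitrarily small sets with $\mathfrak m_{\rm QL}\ge0$ characterizes nonnegative scalar curvature. Among continuous metrics the answer is negative, which is one reason to look for a different test.

\begin{proposition}\label{prop:generic}
Let $M$ be a closed $3$-manifold. For a Baire generic continuous metric $g$, every nonempty open set contains a smooth domain with $\mathfrak m_{\rm QL}>0$, but there is no nonempty open set on which $R_g$ is bounded below in the approximate sense.
\end{proposition}

Two questions are not settled here. We do not compare Definition \ref{def:osc} with the literal polyhedral condition of \cite{Gro14}. Also, when $\Omega$ is not relatively compact, we do not produce one sequence that satisfies Definition \ref{def:approx} on all of $\Omega$.

\section{Preliminaries}

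\subsection{Notation and the Ricci--DeTurck flow}
On $\R^n$, balls $B_r(x)$ are Euclidean, $B_r=B_r(0)$, and integrals without $dV$ are taken with respect to Lebesgue measure. We write
\[
\la y\ra:=1+|y|,\qquad \gamma_t(y):=(4\pi t)^{-n/2}e^{-|y|^2/4t},\qquad \cL h:=\partial_i\partial_jh_{ij}-\Delta\tr h .
\]
Thus $\cL$ is the linearized scalar curvature at the Euclidean metric $\delta$. The letters $C,c,m$ denote positive constants that may change from line to line. They depend only on $n$, unless a subscript indicates otherwise.

A metric $g$ on $\R^n$ is \emph{$\eps$-flat} if it is uniformly continuous and $\|g-\delta\|_\infty\le\eps$. We always take $\eps$ small in terms of $n$. By \cite{KL,Sim}, the Ricci--DeTurck flow
\[
\partial_tg_t=-2\Ric(g_t)+\mathrm{Lie}_Wg_t,\qquad W^k=g_t^{ij}\Gamma_{ij}^k(g_t),
\]
then has a smooth solution for $t>0$ which converges uniformly to $g$ as $t\to0$ and satisfies
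\begin{equation}\label{eq:KL}
|\partial^k(g_t-\delta)|\le C_k\,\eps\,t^{-k/2}\qquad(k\ge0).
\end{equation}
The solution depends continuously on $g\in L^\infty$, it is periodic if $g$ is, and it has bounded derivatives up to $t=0$ if $g$ does. We denote its scalar curvature by $R(x,t)$.

Pulling back $g_t$ by the flow of $-W$ gives a Ricci flow. By \eqref{eq:KL}, the flow of $-W$ moves points by at most $C\eps\sqrt t$ during the time interval $(0,t]$. The heat operator of the Ricci flow corresponds to $\Box:=\partial_t-g_t^{ij}\partial_i\partial_j$, and $\Box R=2|\Ric|^2\ge0$.

\subsection{Distance from the flat metrics}
For a smooth map $u:\R^n\to\R^n$ set $e_u:=\dist(du\,g^{-1/2},SO(n))$. This function does not depend on the choice of oriented coordinates on the domain.

\begin{definition}
Let $\omega:=\la y\ra^{-n-3}$ and $\omega_{x,r}(y):=r^{-n}\omega((y-x)/r)$. For an $\eps$-flat metric we set
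\[
\beta(x,r)^2:=\inf_u\int e_u^2\,\omega_{x,r},\qquad \cE(x,r):=\frac{\beta(x,r)^2}{r^2}.
\]
\end{definition}

The function $\beta$ is continuous, and $\beta\le C\eps$. We use the rigidity estimate of \cite{FJM}: for every ball $B$ and every $u\in W^{1,2}(B;\R^n)$ there is $O\in SO(n)$ with $\int_B|du-O|^2\le C\int_B\dist^2(du,SO(n))$. For an $\eps$-flat metric it gives
\begin{equation}\label{eq:FJM}
\fint_B|du-O|^2\le C\Big(\eps^2+\fint_Be_u^2\Big).
\end{equation}

\begin{lemma}\label{lem:chart}
Let $g$ be $\eps$-flat and let $b>\beta(0,1)$. There is an orientation preserving, $(1+C\eps)$-biLipschitz diffeomorphism $\Phi$ of $\R^n$, affine outside a compact set and with $\Phi(0)=0$, such that $h:=\Phi_*g-\delta$ satisfies
\[
\|h\|_\infty\le C\eps,\qquad\int|h|^2\omega\le Cb^2 .
\]
\end{lemma}

\begin{proof}
If $b\ge\eps$, take the identity. Otherwise let $L:=(\eps/b)^{2/3}>1$, and choose $u$ with $\int e_u^2\omega\le b^2$.

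We first make $u$ affine at infinity. We have $\fint_{B_{2L}}e_u^2\le Cb^2L^3=C\eps^2$. By \eqref{eq:FJM} and the Poincar\'e inequality, there is a rigid motion $A$ with
\[
\fint_{B_{2L}}\big(|du-dA|^2+L^{-2}|u-A|^2\big)\le C\eps^2 .
\]
Using a cutoff function, change $u$ outside $B_L$ so that it equals $A$ outside $B_{2L}$. The new map, still called $u$, satisfies $\int_{\R^n}|du-dA|^2\le C\eps^2L^n$. Hence $\int e_u^2\omega\le b^2+C\eps^2L^{-3}\le Cb^2$.

Call an open ball $B$ \emph{bad} if $\fint_Be_u^2>C_1\eps^2$, where $C_1$ is a large dimensional constant. Balls of radius at least $L$ are not bad, nor are balls disjoint from $B_{2L}$. So all bad balls lie in $B_{4L}$. If $B_\rho(y)\subset B_{4L}$ and $\rho\ge\la y\ra/10$, then $\fint_{B_\rho(y)}e_u^2\le Cb^2\rho^3\le C\eps^2$. Therefore every bad ball $B_\rho(y)$ has $\rho<\la y\ra/10$, and $\omega$ is comparable to a constant on $B_{5\rho}(y)$. By Vitali's lemma, the union $\mathcal B$ of the bad balls satisfies
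\[
\int_{\mathcal B}\omega\le Cb^2/\eps^2 .
\]

Let $d:=\dist(\cdot,\R^n\setminus\mathcal B)$. For small $\tau>0$ choose a smooth $1$-Lipschitz function $\rho$ with $d<\rho<d+\tau$. With a radial mollifier $\eta$ supported in $B_1$, define
\[
\Phi(y):=\int u(y+\rho(y)\xi)\,\eta(\xi)\,d\xi,\qquad
d\Phi(y)=\int du(y+\rho(y)\xi)\,(I+\xi\otimes\nabla\rho(y))\,\eta(\xi)\,d\xi .
\]
The ball $B_{\rho(y)}(y)$ contains a point outside $\mathcal B$, so it is not bad. By \eqref{eq:FJM} and $\int\xi\,\eta=0$, the matrix $d\Phi(y)$ is within $C\eps$ of $SO(n)$ for every $y$. Since $\Phi=A$ outside a compact set, $\Phi$ is a proper local diffeomorphism. It is therefore a $(1+C\eps)$-biLipschitz diffeomorphism, and $e_\Phi\le C\eps$.

Off $\mathcal B$ we have $d\Phi\to du$ uniformly as $\tau\to0$. So, for small $\tau$,
\[
\int e_\Phi^2\,\omega\le C\eps^2\int_{\mathcal B}\omega+Cb^2\le Cb^2 .
\]
Subtract $\Phi(0)$ from $\Phi$, and note that $|h|\circ\Phi\le Ce_\Phi$.
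\end{proof}

\begin{lemma}\label{lem:linear}
In the setting of Lemma \ref{lem:chart}, there is $a\in B_1$ such that the flow starting from $g$ satisfies
\[
|R(0,1)-\gamma_1*\cL h(a)|\le Cb^2 .
\]
\end{lemma}

\begin{proof}
By uniform approximation, with $\Phi$ fixed, we may assume that $g$ is smooth with bounded derivatives. Let $\delta+h_t$ be the Ricci--DeTurck flow starting from $\delta+h$. This flow and $g_t$ are pullbacks of the same Ricci flow, by the uniqueness theorem for complete flows of bounded curvature \cite{CZ}. The bound on the displacement of points shows that $R(0,1)=R_{\delta+h_1}(a)$ for some $a$ with $|a|\le C\eps$.

The equation has the form
\[
\partial_th_t-\Delta h_t=\partial_iF^i+F^0,\qquad |F^i|\le C|h_t||\partial h_t|,\quad|F^0|\le C|\partial h_t|^2 .
\]
Multiply by $h_t\omega$ and use $|h_t|\le C\eps$ and $|\nabla\omega|\le C\omega$. This gives
\[
\sup_{t\le1}\int|h_t|^2\omega+\int_0^1\!\!\int|\partial h_t|^2\omega\le Cb^2 .
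\]
For $t\ge1/4$ the equation is a linear parabolic system for $h_t$ whose coefficients are controlled by \eqref{eq:KL}. Hence $|\partial^kh_t|\le C_kb\la y\ra^{m}$ for $t\in[1/2,1]$.

In Duhamel's formula for $\partial^2(h_1-\gamma_1*h)(a)$, place the derivatives on the heat kernel when $t\le1/2$, and on $F^i,F^0$ when $t\ge1/2$. Both parts are $O(b^2)$. Finally, $R_{\delta+h_1}=\cL h_1+O(|h_1||\partial^2h_1|+|\partial h_1|^2)$.
\end{proof}

\section{Oscillators on almost flat metrics}

This section is devoted to the following estimate.

\begin{theorem}\label{thm:decay}
There is $C_0=C_0(n)\ge1$ such that for every integer $N\ge1$ there is $\eps>0$ with the following property. Let $g$ be $\eps$-flat, let $|\kappa|\le1$, and assume \eqref{eq:osc} for all confining maps on $B_1$. Then, for all $x\in B_{1/4}$ and $0<r\le\eps$,
\begin{equation}\label{eq:decay}
\sum_{j=1}^N\fint_{B_r(x)}\cE(y,2^{-j}r)\,dy\le C_0\big(R(x,r^2)-\kappa\big)+C_0^2\big(\cE(x,r)+r^{1/2}\big).
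\end{equation}
\end{theorem}

\subsection{Normalization and test maps}
Fix $N$, and suppose that \eqref{eq:decay} fails along a sequence $(g,\kappa,x,r,\eps)$ with $\eps\to0$. We omit the index of the sequence and pass to subsequences freely. All limits refer to this sequence. The constants $C,c,m$ are independent of the sequence, of $N$ and of $C_0$.

Move $x$ to the origin, and rescale the coordinates and the lengths by $1/r$. The curvature bound becomes $\kappa r^2$. Set $b^2:=\beta(0,1)^2+r^{5/2}$ in the rescaled metric. Now use the chart of Lemma \ref{lem:chart}, and move the point given by Lemma \ref{lem:linear} to the origin. In these coordinates the rescaled metric, still called $g$, is $\delta+h$ with
\begin{equation}\label{eq:norm}
\|h\|_\infty\le C\eps,\qquad\int|h|^2\omega\le Cb^2,\qquad r^{5/4}\le b\le C\eps .
\end{equation}
In particular $r^2=o(b)$ and $r^3=o(b^2)$. Define, in the new coordinates,
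\[
\ell:=\frac{\gamma_1*\cL h(0)-\kappa r^2}{b^2},\qquad
\cS:=\frac1{b^2}\sum_{j=1}^N4^j\int_{B_3}\beta(y,2^{-j})^2\,dy .
\]
The change of chart alters $\beta$ by a bounded factor and maps $B_1$ into $B_3$. After multiplication by $r^2/b^2$, the left side of \eqref{eq:decay} is at most $C\cS$. By Lemma \ref{lem:linear}, the right side is at least $C_0(\ell-C)+C_0^2$. Testing with the identity map gives
\begin{equation}\label{eq:trivial}
\beta(y,2^{-j})\le C_Nb\qquad(y\in B_3,\ j\le N),
\end{equation}
so $\cS$ is bounded and $\ell$ cannot tend to $+\infty$. We reach a contradiction for large $C_0$, and so prove Theorem \ref{thm:decay}, once we show that
\begin{equation}\label{eq:claim}
\liminf\ell\ge-C,\qquad\text{and}\qquad \limsup\cS\le C(\ell_\infty+C)\quad\text{if }\ell\to\ell_\infty\in\R .
\end{equation}

The test maps are built from approximately harmonic coordinates. Let $\Lambda:=\log(1/b)$. Choose a smooth $h'$ with $|h-h'|\le b^2$, and put $f:=h'-\frac12(\tr h')\delta$.

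\begin{lemma}\label{lem:corrector}
There is a smooth map $z:\R^n\to\R^n$, supported in $B_{2\Lambda}$, such that $\Delta z=\dv f$ in $B_\Lambda$ and
\begin{equation}\label{eq:z}
\int_{B_1(y)}\big(|z|^p+|dz|^p\big)\le C\eps^{p-2}b^2\la y\ra^{m}\qquad\text{for all }y\in\R^n,\ p\in\{2,4,2n\}.
\end{equation}
\end{lemma}

\begin{proof}
Write $f=\sum_{k\ge0}f_k$ with a smooth dyadic partition of unity, so that $f_k$ is supported in $B_{2^{k+1}}$ and vanishes on $B_{2^{k-1}}$ for $k\ge1$. Let $z_k$ solve $\Delta z_k=\dv f_k$ with
\[
\|dz_k\|_{L^2}\le\|f_k\|_{L^2}\le Cb\,2^{k(n+3)/2}.
\]
For $k\ge1$, subtract from $z_k$ its second order Taylor polynomial at the origin, which is harmonic. By the interior estimates for harmonic functions, this polynomial has gradient at most $Cb\,2^{3k/2}\la y\ra$, and the remainder has gradient at most $Cb\,2^{-k/2}|y|^2$ on $B_{2^{k-2}}$.

So the modified series converges to a smooth solution on $\R^n$. Normalized to have zero mean on $B_1$, it satisfies \eqref{eq:z} for $p=2$. The other exponents follow from \eqref{eq:norm} and the interior Calder\'on--Zygmund estimate. Finally, cut off between the radii $\Lambda$ and $2\Lambda$.
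\end{proof}

By \eqref{eq:z}, $z\to0$ in $W^{1,2n}(\R^n)$, and hence uniformly. Set
\[
u(y):=y+z(y),\qquad\Sigma:=du\,g^{-1}du^{T},\qquad\sigma:=\Sigma^{1/2}-I .
\]
Then $\|du\|_1=n+\tr\sigma$, and
\begin{equation}\label{eq:sigma}
\sigma=\sym dz-\tfrac12h+O(|h|^2+|dz|^2).
\end{equation}
By \eqref{eq:norm} and \eqref{eq:z} with $p=4$,
\begin{equation}\label{eq:quad}
|h|^2+|dz|^2=o(b)\qquad\text{in }L^2(\la y\ra^{-m}dy).
\end{equation}
Passing to a subsequence, $h/b\rightharpoonup H$ and $\sigma/b\rightharpoonup S$ weakly in $L^2(\la y\ra^{-m}dy)$, with norms at most $C$. The equation for $z$, and the fact that $\cL$ annihilates symmetrized gradients, give
\begin{equation}\label{eq:gauge}
\dv S=\tfrac12\nabla\tr S,\qquad\cL H=-2\cL S=\Delta\tr S .
\end{equation}

\subsection{Second order expansion of the ground state energy}
Fix $t\in(0,1/2]$. For $a\in\R^n$ put $w:=u-a$, and consider the quadratic form of the oscillator associated with the map $w/4t$, multiplied by $4$:
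\[
Q(\phi):=\int\Big(4|\nabla\phi|_g^2+\Big(\frac{|w|^2}{4t^2}-\frac{\|du\|_1}t\Big)\phi^2\Big)dV .
\]
It is defined on the Hilbert space $\cV$ with norm $\|\phi\|_\cV^2=\int(|\nabla\phi|^2+\la y-a\ra^2\phi^2)$.

Its approximate ground state is $\phi_0:=\gamma_t(w)^{1/2}$. We have $4|\nabla\phi_0|_g^2=\Sigma(w,w)\gamma_t(w)/4t^2$ and $\tr\Sigma+n-2\|du\|_1=|\sigma|^2$. Together with
\begin{equation}\label{eq:gauss}
\partial_i\partial_j\gamma_t(y)=\Big(\frac{y_iy_j}{4t^2}-\frac{\delta_{ij}}{2t}\Big)\gamma_t(y),
\end{equation}
these give the exact identity
\begin{equation}\label{eq:exact}
Q(\phi_0)=\mathcal A_t(a)+\frac1{2t}\int|\sigma|^2\gamma_t(w)\,dV,\qquad
\mathcal A_t(a):=\int(\Sigma+I):(\nabla^2\gamma_t)(w)\,dV .
\end{equation}
Expand $\mathcal A_t$ to first order in $(h,z)$. The terms containing $z$ add up to
\[
2\int\big(\partial_iz_j\,\partial_i\partial_j\gamma_t+z_j\,\partial_j\Delta\gamma_t\big)=0,
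\]
where $\gamma_t$ is evaluated at $y-a$. Therefore, for $0<t\le1$,
\begin{equation}\label{eq:A}
|\mathcal A_t(a)+\gamma_t*\cL h(a)|\le C_tb^2\la a\ra^m .
\end{equation}

Let $\|\cdot\|_{a,t}$ be the norm of $L^2(\gamma_t(y-a)dy)$. Define the vector field $Y_a(y):=S(y)(y-a)$, and let
\[
D_t(a):=\inf_\varphi\|Y_a-\nabla\varphi\|_{a,t}^2
\]
be its squared distance from the gradients.

\begin{lemma}\label{lem:expansion}
For fixed $t\in(0,1/2]$, far enough along the sequence, and for all $|a|\le\Lambda$,
\begin{equation}\label{eq:P}
Q(\phi_0)\le-\kappa r^2+b^2P(a),\qquad\text{where }P(a)\le C_t\la a\ra^m .
\end{equation}
If $\dv S=0$, then for every fixed $a$
\begin{equation}\label{eq:Psharp}
\limsup P(a)\le\frac1{4t^2}\big(\|Y_a\|_{a,t}^2-D_t(a)\big).
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: confinement.} Let $U$ be the original unit ball. In the original coordinates define $\Theta(y):=(2|y|-1)_+^2/(1-|y|)^2$ on $U$. In the present coordinates, $|\nabla\Theta|\le Cr(1+\Theta)^{3/2}$, and on the support of $\Theta$ we have $c/r\le|y|\le C/r$. Since $\Lambda\le C\log(1/r)$, there $u(y)=y$.

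Put $v:=w/4t$ and $\theta:=1+r^3\Theta$. Then $\theta v$ is a confining map on $U$, with $\chi=\theta^{-1/2}$. On the support of $\Theta$, its potential exceeds that of $v$ by at least
\[
(\theta^2-1)|v|^2-(\theta-1)\|dv\|_1-|\nabla\theta|_g|v|
\ge c_t(r\Theta+r^4\Theta^2)-C_tr^3(1+\Theta^{3/2})\ge-C_tr^3 ,
\]
because $r\Theta+r^4\Theta^2\ge2r^{5/2}\Theta^{3/2}$. Elsewhere the two potentials agree. By \eqref{eq:osc}, there is a nonzero $\phi\in\cV$ with
\begin{equation}\label{eq:low}
Q(\phi)\le\bar\lambda\int\phi^2dV,\qquad\bar\lambda:=-\kappa r^2+C_tr^3 .
\end{equation}

\emph{Step 2: the rough bound.} Let $Q_*$ be the form $Q$ for $h=0$ and $z=0$. Its kernel is spanned by $\phi_*:=\gamma_t(y-a)^{1/2}$. It satisfies $Q_*(\varphi\phi_*)=4\|\nabla\varphi\|_{a,t}^2$, and it is coercive on the $L^2$-orthogonal complement of $\phi_*$.

Since $h,z\to0$ uniformly and $dz\to0$ in $L^{2n}$, the Sobolev inequality gives $|Q(\psi)-Q_*(\psi)|\le o(1)\|\psi\|_\cV^2$, uniformly in $a$. Also $\phi_0-\phi_*\to0$ in $L^2$, uniformly in $a$. Hence
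\[
Q(\psi)-\bar\lambda\int\psi^2dV\ge c_t\|\psi\|_\cV^2\qquad\text{for }\psi\perp\phi_0\text{ in }L^2(dV).
\]
We may therefore normalize the function in \eqref{eq:low} as $\phi=\phi_0+\psi$ with $\psi\perp\phi_0$. This yields
\begin{equation}\label{eq:sup}
Q(\phi_0)\le\bar\lambda\int\phi_0^2\,dV+\sup_{\psi\perp\phi_0}\Big(-2Q(\phi_0,\psi)-Q(\psi)+\bar\lambda\int\psi^2dV\Big).
\end{equation}
Comparing with $Q_*(\phi_*,\psi)=0$ and $\int\phi_*^2=1$, and using \eqref{eq:norm} and \eqref{eq:z}, we find
\[
|Q(\phi_0,\psi)|\le C_tb\la a\ra^m\|\psi\|_\cV,\qquad\Big|\int\phi_0^2\,dV-1\Big|\le C_tb\la a\ra^m .
\]
So the first term on the right of \eqref{eq:sup} is $-\kappa r^2+o(b^2)\la a\ra^m$, and the supremum is at most $C_tb^2\la a\ra^m$. This proves \eqref{eq:P}, where $b^2P(a)$ is $\kappa r^2$ plus the right side of \eqref{eq:sup}.

\emph{Step 3: the sharp bound.} Fix $a$. The chain rule gives
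\[
Q(\phi_0,\psi)=\int\Big(\frac{\tr\Sigma-\|du\|_1}t-\frac{(\Sigma-I)(w,w)}{4t^2}\Big)\phi_0\psi\,dV
-\frac1t\sum_k\int g\big(\nabla u^k,\nabla(w^k\phi_0\psi)\big)\,dV .
\]
In the last sum,
\[
\sqrt{\det g}\;g^{ij}\partial_ju^k=(\delta_{ik}+\partial_iz^k-f_{ik})+F_{ik},\qquad |F|\le C(|h|^2+|h||dz|+b^2).
\]
The term in brackets is divergence free in $B_\Lambda$, and $\phi_0\le C_te^{-c_t\Lambda^2}=o(b^2)$ outside $B_{\Lambda/2}$. By \eqref{eq:quad}, both $F$ and $|F||dz|$ are $o(b)$ in $L^2(\la y\ra^{-m}dy)$. So the last sum is $o(b)\|\psi\|_\cV$.

In the first integral, $\tr\Sigma-\|du\|_1=\tr\sigma+|\sigma|^2$ and $\Sigma-I=2\sigma+\sigma^2$. The quadratic terms again contribute $o(b)\|\psi\|_\cV$. The embedding $\cV\subset L^2$ is compact, so $b^{-1}Q(\phi_0,\cdot)$ converges in the norm of $\cV^*$ to the functional
\[
\psi\mapsto\int\Big(\frac{\tr S}t-\frac{S(y-a,y-a)}{2t^2}\Big)\phi_*\psi .
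\]
If $\dv S=0$, the bracket times $\phi_*^2$ equals $t^{-1}\dv(\phi_*^2Y_a)$. Near-maximizers in \eqref{eq:sup} are $O(b)$ in $\cV$. Divide them by $b$, and write their weak limit as $\varphi\phi_*$. By lower semicontinuity of $Q_*$,
\[
\limsup P(a)\le\sup_\varphi\int\Big(\frac2tY_a\cdot\nabla\varphi-4|\nabla\varphi|^2\Big)\phi_*^2
=\frac1{4t^2}\big(\|Y_a\|_{a,t}^2-D_t(a)\big).\qedhere
\]
\end{proof}

\subsection{Proof of the decay estimate}

\begin{proof}[Proof of Theorem \ref{thm:decay}]
It remains to prove \eqref{eq:claim}.

\emph{Step 1: the limit is transverse and traceless.} By \eqref{eq:exact}, \eqref{eq:A} and \eqref{eq:P} with $t=1/2$,
\begin{equation}\label{eq:rough}
\gamma_{1/2}*\cL h(a)-\kappa r^2\ge-Cb^2\la a\ra^m\qquad(|a|\le\Lambda).
\end{equation}
Integrate against $\gamma_{1/2}(a)$. The region $|a|>\Lambda$ contributes $O(e^{-c\Lambda^2})=o(b^2)$, so $\liminf\ell\ge-C$.

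Assume from now on that $\ell\to\ell_\infty\in\R$. Dividing \eqref{eq:rough} by $b$ gives $\gamma_{1/2}*\cL H\ge0$. On the other hand, $\gamma_1*\cL H(0)=0$, because $\ell$ is bounded. Hence $\gamma_{1/2}*\cL H\equiv0$, and the tempered distribution $\cL H$ vanishes.

By \eqref{eq:gauge}, $\tr S$ is a harmonic polynomial whose degree and coefficients are at most $C$. Since $n\ge2$, there is a harmonic polynomial vector field $p$, with similar bounds, such that $\dv p=-\tr S$. Add to $z$ the field $bp$, cut off between the radii $\Lambda$ and $2\Lambda$. The conclusions of Lemma \ref{lem:corrector} still hold, hence so does everything derived from them, and now
\[
\tr S=0,\qquad\dv S=0 .
\]

\emph{Step 2: averaging over the center.} Passing to a subsequence, the limit
\[
\mathsf d:=\lim b^{-2}\int|\sigma|^2\gamma_1-\int|S|^2\gamma_1\ \ge0
\]
exists. Fix $t\in(0,1/2]$, and integrate \eqref{eq:P} against $\gamma_{1-t}(a)$. Since $|Q(\phi_0)|\le C_t$ for all $a$, the region $|a|>\Lambda$ again contributes $o(b^2)$. By \eqref{eq:exact} and the semigroup property,
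\[
\int Q(\phi_0)\,\gamma_{1-t}(a)\,da=\mathcal A_1(0)+\frac1{2t}\int|\sigma|^2\gamma_1(u)\,dV .
\]
Now use \eqref{eq:A} at time $1$, where the constant is dimensional. Then use \eqref{eq:Psharp} and Fatou's lemma. We obtain
\[
-\ell_\infty-C+\frac1{2t}\Big(\mathsf d+\int|S|^2\gamma_1\Big)\le\frac1{4t^2}\int\big(\|Y_a\|^2_{a,t}-D_t(a)\big)\gamma_{1-t}(a)\,da .
\]
By \eqref{eq:gauss} and the semigroup property,
\[
\frac1{4t^2}\int\|Y_a\|_{a,t}^2\,\gamma_{1-t}(a)\,da=\int S^2:\nabla^2\gamma_1+\frac1{2t}\int|S|^2\gamma_1 .
\]
The first integral on the right is at most $C$. The second term cancels the same term on the left of the previous inequality. Thus, with $C$ independent of $t$,
\begin{equation}\label{eq:key}
\frac{\mathsf d}{2t}+\frac1{4t^2}\int D_t(a)\,\gamma_{1-t}(a)\,da\le\ell_\infty+C .
\end{equation}
We enlarge $C$ so that $\ell_\infty+C\ge1$. Letting $t\to0$ gives $\mathsf d=0$. Hence $\sigma/b\to S$ \emph{strongly} in $L^2_{\rm loc}$.

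\emph{Step 3: the limit has one derivative.} Let $\vartheta_{jkl}$ be a constant tensor, antisymmetric in $j,k$. Writing $\gamma=\gamma_t(y-a)$, set
\[
Z_j:=-2t\,\vartheta_{jkl}\,\frac{\partial_k\partial_l\gamma}{\gamma}.
\]
By antisymmetry $\dv(\gamma Z)=0$, so $Z$ is orthogonal to all gradients in $L^2(\gamma\,dy)$. Moreover $\|Z\|_{a,t}\le C|\vartheta|$. We have
\[
(y-a)_q\,\partial_k\partial_l\gamma=-2t\,\partial_k\partial_l\partial_q\gamma-\delta_{qk}\partial_l\gamma-\delta_{ql}\partial_k\gamma .
\]
Multiply by $S_{jq}\vartheta_{jkl}$ and integrate. The first term vanishes because $\dv S=0$, and the second because $S$ is symmetric. Therefore
\[
\int Y_a\cdot Z\,\gamma=-2t\,\vartheta_{jkl}\,\gamma_t*\partial_kS_{jl}(a).
\]
Optimizing over $\vartheta$, we get $D_t(a)\ge c\,t^2|\gamma_t*\curl S(a)|^2$, where $(\curl S)_{jkl}:=\partial_kS_{jl}-\partial_jS_{kl}$.

Insert this in \eqref{eq:key} and let $t\to0$. We find that $\curl S\in L^2(B_8)$, with squared norm at most $C(\ell_\infty+C)$. Let $\zeta$ be a cutoff function equal to $1$ on $B_5$ and supported in $B_6$. Since $\dv S=0$, the div-curl estimate shows that $\tilde S:=\zeta S$ satisfies
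\begin{equation}\label{eq:W12}
\|\tilde S\|_{W^{1,2}(\R^n)}^2\le C(\ell_\infty+C).
\end{equation}

\emph{Step 4: smaller scales.} Fix $y\in B_3$ and $\rho=2^{-j}$. Let $\tilde S_\rho:=\gamma_{\rho^2}*\tilde S$, and let $A_{y,\rho}$ be its first order Taylor polynomial at $y$. Every affine field of symmetric matrices is a symmetrized gradient. So there is a quadratic vector field $q$ with
\[
\sym dq=-A_{y,\rho},\qquad|dq(y')|\le C\big(|\tilde S_\rho(y)|+|\nabla\tilde S_\rho(y)|\big)\la y'\ra .
\]
Test the definition of $\beta(y,\rho)$ with $u':=\mathrm{id}+\zeta z+bq$.

On $B_5$, \eqref{eq:sigma} and \eqref{eq:quad} give $e_{u'}\le|\sigma-bA_{y,\rho}|+o(b)$, where the error is measured in $L^2$. Outside $B_5$ we use $e_{u'}\le C(|h|+|d(\zeta z)|+b|dq|)$ and $\omega_{y,\rho}\le C\rho^3\omega$. By the strong convergence from Step 2,
\begin{equation}\label{eq:small}
\limsup\frac{\beta(y,\rho)^2}{b^2}\le\int|\tilde S-A_{y,\rho}|^2\omega_{y,\rho}+C\rho^3\big(1+|\tilde S_\rho(y)|^2+|\nabla\tilde S_\rho(y)|^2\big).
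\end{equation}
For $k\in\R^n$, Taylor's formula gives
\[
\int\big|e^{ik\cdot\xi}-e^{-|k|^2}(1+ik\cdot\xi)\big|^2\omega(\xi)\,d\xi\le C\min\{|k|^3,1\}.
\]
Also $\sum_{j\ge1}4^j\min\{|2^{-j}k|^3,1\}\le C|k|^2$. By Plancherel's theorem,
\[
\sum_{j\ge1}4^j\int_{\R^n}\!\int|\tilde S-A_{y,2^{-j}}|^2\,\omega_{y,2^{-j}}\,dy\le C\int|\nabla\tilde S|^2 .
\]
Multiply \eqref{eq:small} by $4^j$, integrate over $y\in B_3$ and sum over $j\le N$. Fatou's lemma applies thanks to \eqref{eq:trivial}. The last term of \eqref{eq:small} contributes at most $C\sum_j2^{-j}(1+\|\tilde S\|_{W^{1,2}}^2)$. By \eqref{eq:W12}, we conclude that $\limsup\cS\le C(\ell_\infty+C)$, with $C$ independent of $N$. This is \eqref{eq:claim}.
\end{proof}

\section{Proof of the main results}

\subsection{Producing smooth approximations}

\begin{proposition}\label{prop:local}
There are $\eps,t_*>0$, depending only on $n$, with the following property. Let $g$ be $\eps$-flat and $8\mathbb Z^n$-periodic, let $|\kappa|\le1$, and assume \eqref{eq:osc} for all confining maps on $B_1$. Then
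\[
R(x_0,t_0)\ge\kappa-C\sqrt{t_0}\qquad\text{for all }x_0\in B_{1/8},\ 0<t_0\le t_* .
\]
\end{proposition}

\begin{proof}
Fix an integer $N\ge16C_0^2$, and choose $\eps$ so that Theorem \ref{thm:decay} and Lemma \ref{lem:weights} apply. Let $\varrho_t$ be the probability densities on $\R^n/8\mathbb Z^n$ given by that lemma, and set
\[
\bar\cE(r):=\int\cE(x,r)\,\varrho_{r^2}(x)\,dx,\qquad G:=\kappa-\sup_{0<t\le t_0}\int R(\cdot,t)\,\varrho_t .
\]
By Lemma \ref{lem:weights}(1), it suffices to show that $G\le Ct_0$. We may assume $G>0$.

Outside $B_{1/4}$, inequality \eqref{eq:decay} holds with an additional error $Cr^{-2}$, because $\beta\le C\eps$ and $|R(\cdot,r^2)|\le Cr^{-2}$. Integrate it against $\varrho_{r^2}$, and use items (2) and (3) of Lemma \ref{lem:weights}. For $r\le t_0^4$ we get
\begin{equation}\label{eq:iterate}
C_0G+\frac18\sum_{j=1}^N\bar\cE(2^{-j}r)\le C_0^2\big(\bar\cE(r)+\iota(r)\big),\qquad\iota(r):=r^{1/2}+Cr^{-2}e^{-1/\sqrt{t_0}} .
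\end{equation}
By the choice of $N$, there is $r'\in[2^{-N}r,r/2]$ with $\bar\cE(r')\le\frac12(\bar\cE(r)+\iota(r))$.

Start from $r_0:=t_0^4$, for which $\bar\cE(r_0)\le Ct_0^{-8}$, and repeat this step $k:=\lceil9\log_2(1/t_0)\rceil$ times. If $t_*$ is small, all the radii $r_0,\dots,r_k$ lie in $[t_0^{4+10N},t_0^4]$, where $\iota\le2t_0^2$. Hence
\[
\bar\cE(r_k)\le2^{-k}\bar\cE(r_0)+2t_0^2\le Ct_0 .
\]
Now \eqref{eq:iterate} with $r=r_k$ gives $G\le Ct_0$.
\end{proof}

\subsection{Necessity of the oscillator inequality}

\begin{proposition}\label{prop:necessary}
If $R_g\ge\kappa$ in the approximate sense on a neighborhood of the closure of a coordinate ball $U$, then \eqref{eq:osc} holds for every confining map on $U$.
\end{proposition}

\begin{proof}
Assume first that $g$ is smooth, with $R_g\ge\kappa$ on $U$. Identify $U$ with $B_1$. Extend $g|_{\overline U}$ to a smooth metric on $\R^n$ that is Euclidean outside a compact set. For $v=\chi^{-2}v_0$, extend $\chi$ by zero and $v_0$ by $v_0(y/|y|)$. For large $T$ set $v_T:=\max\{\chi,1/T\}^{-2}v_0$. Then
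\begin{equation}\label{eq:vT}
\|dv_T\|_1\le\tfrac12|v_T|^2+C_{g,v}\quad\text{on }\R^n,\qquad|v_T|\ge c_vT^2\quad\text{outside }U,
\end{equation}
with constants independent of $T$.

On $\Lambda^*\R^n$ consider the two anticommuting Clifford actions $c_i=e_i\wedge{}-\iota_{e_i}$ and $\hat c_i=e_i\wedge{}+\iota_{e_i}$. Let $E_i:=g^{-1/2}\partial_i$. Equip the trivial bundle $\R^n\times\Lambda^*\R^n$ with the spin connection determined by the frame $E_i$ and the action $c_i$. This connection commutes with the $\hat c_j$. The operator
\[
\mathcal D:=\sum_ic_i\nabla_{E_i}+\sum_jv_T^j\,\hat c_j
\]
exchanges even and odd forms, and the Lichnerowicz formula reads
\[
\mathcal D^2=\nabla^*\nabla+\frac{R_g}4+|v_T|^2+\sum_{i,j}(E_iv_T^j)\,c_i\hat c_j .
\]
By the singular value decomposition, the last term has operator norm at most $\|dv_T\|_1$.

At infinity $|v_T|$ is bounded below and $dv_T\to0$, so $\mathcal D:W^{1,2}\to L^2$ is Fredholm. Deforming $g$ linearly to $\delta$ does not change its index from even to odd forms. For $g=\delta$ we have $\mathcal D=d+d^*+v_T\wedge{}+\iota_{v_T}$, whose index is the degree of $v_T$ at infinity; this is the index theorem of \cite{Cal,BS}, in the form of \cite{Wit}. So $\mathcal D$ has a kernel element $\psi_T$ of unit $L^2$-norm. By Kato's inequality, $\phi_T:=|\psi_T|$ satisfies
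\[
\int\Big(|\nabla\phi_T|^2+\Big(\frac{R_g}4+|v_T|^2-\|dv_T\|_1\Big)\phi_T^2\Big)dV\le0 .
\]
By \eqref{eq:vT}, $\phi_T$ is bounded in $W^{1,2}$, and its $L^2$-norm outside $U$ tends to zero as $T\to\infty$. A subsequence converges weakly in $W^{1,2}$ and strongly in $L^2$ to some $\phi\in W^{1,2}_0(U)$ of unit norm. Fatou's lemma gives $\lambda_g(v)\le-\kappa/4$.

Now let $g$ be the uniform limit of smooth metrics $g_j$ with $R_{g_j}\ge\kappa-o(1)$ on $U$. Since $\|dv\|_1\le\frac12|v|^2+C_{g,v}$, almost minimizers $\phi_j$ for $\lambda_{g_j}(v)$ have $\int(|\nabla\phi_j|^2+|v|^2\phi_j^2)\,dV$ uniformly bounded. Replacing $g_j$ by $g$ therefore changes their energy by $o(1)$. Hence $\lambda_g(v)\le\liminf_j\lambda_{g_j}(v)\le-\kappa/4$.
\end{proof}

\subsection{Proof of the main results and consequences}
We recall the following facts from \cite[Section 3]{BG}. Let $g$ be a continuous metric on a closed manifold. There are a smooth background Ricci flow $\bar g_t$, a time $T>0$ and a $C^0$-neighborhood of $g$ with these properties. The Ricci--DeTurck flow from any metric in the neighborhood exists on $(0,T]$ and attains its initial value uniformly. It is uniformly equivalent to $\bar g_t$, and it satisfies $|R|\le A/t$ with a uniform constant $A$. At each positive time it depends continuously, in $C^2$, on the initial value. It is smooth up to $t=0$ if the initial value is smooth.

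\begin{proof}[Proof of Theorem \ref{thm:main}]
The implication (3)$\Rightarrow$(1) is Proposition \ref{prop:necessary}. The implications (1)$\Rightarrow$(2) and (4)$\Rightarrow$(3) are immediate.

Assume (2), and let $p\in\Omega$. Choose a chart centered at $p$ with $g(p)=\delta$. Rescale the chart and the metric so that the new curvature bound lies in $[-1,1]$, the oscillator inequality holds on $B_1$, and $|g-\delta|\le\eps$ on $B_3$. Extend $g|_{B_2}$ to a periodic $\eps$-flat metric, and apply Proposition \ref{prop:local}. After undoing the rescaling, we obtain a neighborhood $V_p$ of $p$ and smooth metrics converging uniformly to $g$ on $V_p$, with scalar curvature at least $\kappa-o(1)$.

Let $\Omega'\Subset\Omega$. Doubling a compact smooth neighborhood of $\overline{\Omega'}$ and extending the metric, we may suppose that $M$ is closed. Let $g_t$ be the Ricci--DeTurck flow from $g$, and fix $p\in\overline{\Omega'}$. With a cutoff function, and after shrinking $V_p$, extend the metrics above to smooth metrics $g^j\to g$ on $M$.

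Apply Lemma \ref{lem:barrier} to the flows starting from $g^j$, and let $j\to\infty$. We find that $\liminf_{t\to0}\inf R_{g_t}\ge\kappa$, where the infimum is taken over a neighborhood of $p$. By compactness,
\[
\liminf_{t\to0}\ \inf_{\Omega'}R_{g_t}\ge\kappa .
\]
On the original manifold, glue $g_t$ near $\overline{\Omega'}$ to fine smooth approximations of $g$ elsewhere. These metrics are complete and prove (3). If $\Omega=M$ is closed, take $\Omega'=M$. Since $\min_MR_{g_t}$ is nondecreasing in $t$, (4) follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mass}]
By Theorem \ref{thm:main}, $R_g\ge0$ in the approximate sense on every $\Omega'\Subset M\setminus K$. The first assertion then follows from \cite[Theorem 1.5]{AFNP}. The others are the conclusions of \cite[Theorems 1.4 and 1.6]{AFNP}. The curvature hypothesis enters their proofs only through \cite[Theorem 1.5 and Proposition 4.2]{AFNP}. The proof of that proposition uses the approximating metrics on a single ball, which is fixed before they are chosen. So approximation on relatively compact sets suffices.
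\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:generic}]
Let $g$ be smooth, and use normal coordinates at a point $p$. Choose $\psi\in C_c^\infty(\R^3)$ equal to $|y|^2$ near the origin, and set $\varphi_s:=\pm s^{3/2}\psi(y/s)$. As $s\to0$, the metrics $e^{2\varphi_s}g$ converge uniformly to $g$, and their scalar curvature at $p$ tends to $\mp\infty$.

Fix a nonempty open set $V$. The metrics for which $V$ contains a smooth domain with $\mathfrak m_{\rm QL}>0$ form a $C^0$-open set. This set is dense, because small geodesic balls centered at a point of positive scalar curvature have positive quasi-local mass; see \cite[(1.4)]{AFNP}.

The metrics with $R\ge-k$ in the approximate sense on $V$ form a closed set. By Gromov's theorem, its smooth elements satisfy $R\ge-k$ on $V$, so it has empty interior. Let $V$ run through a countable basis and $k$ through the positive integers, and apply Baire's theorem.
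\end{proof}

\appendix

\section{Auxiliary results}

The first lemma provides the weights used in Proposition \ref{prop:local}.

\begin{lemma}\label{lem:weights}
For every $N$ there is $\eps>0$ with the following property. Let $g$ be $\eps$-flat and $8\mathbb Z^n$-periodic, let $x_0\in B_{1/8}$, and let $0<t_0\le\eps$. Then there are probability densities $\varrho_t$ on $\mathbb T:=\R^n/8\mathbb Z^n$, for $0<t\le t_0$, such that:
\begin{enumerate}
\item $\int R(\cdot,t)\varrho_t\le R(x_0,t_0)+C\sqrt{t_0}$;
\item $\int_{\mathbb T\setminus B_{1/4}}\varrho_t\le Ce^{-1/\sqrt{t_0}}$;
\item $\varrho_s(y)\le8\varrho_{r^2}(x)$ whenever $r\le t_0^4$, $|x-y|\le r$ and $4^{-N}r^2\le s\le r^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the Ricci flow on $\mathbb T\times(0,t_0]$ that corresponds to $g_t$ and equals it at time $t_0$. Let $e^{-F}$ solve the conjugate heat equation on this flow. As its value at $t_0$, take a smooth probability density comparable to $t_0^{-2n}e^{-|y-x_0|/t_0^2}$, with $|\nabla F|\le Ct_0^{-2}$. Let $\varrho_t\,dy$ be the measure $e^{-F}dV$, transported back to the coordinates of $g_t$. For every smooth function $\psi$,
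\[
\frac d{dt}\int\psi\,\varrho_t=\int(\Box\psi)\,\varrho_t .
\]

Take $\psi=R$. Since $\Box R\ge0$ and $|\nabla R(\cdot,t_0)|\le Ct_0^{-3/2}$, we get (1).

Next take $\psi=e^{\zeta/\sqrt{t_0}}$, where $0\le\zeta\le1$ vanishes on $B_{3/16}$ and equals $1$ outside $B_{1/4}$. Then $\Box\psi\ge-C\psi/t_0$, so $\int\psi\varrho_t\le C\int\psi\varrho_{t_0}\le C$. This gives (2).

For (3), we work on the Ricci flow, where $-\partial_tF=\Delta F-|\nabla F|^2+R$. Bochner's formula and \eqref{eq:KL} give
\[
(-\partial_t-\Delta+2\nabla F\cdot\nabla)|\nabla F|^2\le\frac{C\eps}t|\nabla F|^2+\frac{C\eps}{t^{3/2}}|\nabla F| .
\]
By the maximum principle,
\[
|\nabla F|\le C(t_0/t)^{C\eps}t_0^{-2}+C\eps t^{-1/2}.
\]
Hence $|\nabla F|\le C\eps t^{-1/2}$ for $t\le2t_0^8$. Interior estimates for the equation satisfied by $\nabla F$ then give $|\nabla^2F|+|\partial_tF|\le C\eps/t$ for $t\le t_0^8$. So $F$ varies by at most $CN\eps$ between the two points in (3). Since $\det g_t=1+O(\eps)$, item (3) follows when $\eps$ is small.
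\end{proof}

The second lemma is a form of Bamler's local estimate \cite{Bam}. We include a proof for completeness.

\begin{lemma}\label{lem:barrier}
Let $g_t$, $0\le t\le T$, be a smooth Ricci--DeTurck flow on a closed manifold. Assume that it is uniformly equivalent to its background $\bar g_t$ and that $|R|\le A/t$. Let $\psi$ be a smooth function such that $R_{g_0}\ge\kappa$ on $\{\psi\ge0\}$. Then
\[
R_{g_t}\ge\kappa-\frac{A'}te^{-\mu\psi^2/t}\qquad\text{on }\{\psi\ge0\},
\]
where $A',\mu>0$ depend only on $A$, $T$, $\psi$, the background, the equivalence constant and an upper bound for $|\kappa|$.
\end{lemma}

\begin{proof}
The heat operator is $\Box=\partial_t-g_t^{ij}\bar\nabla_i\bar\nabla_j$, and $\Box R\ge0$. Let $\Psi:=t^{-1}e^{-\mu\psi^2/t}$. For small $\mu$,
\[
\frac{\Box\Psi}\Psi\ge\frac{\mu\psi^2}{2t^2}-\frac{A_1}t,
\]
with $A_1$ depending only on the listed data. So $\Box\Psi\ge0$ on the region $\{\psi\ge A_2\sqrt t\}$, where $A_2^2:=2A_1/\mu$. Choose $A'$ so large that $A'\Psi\ge|\kappa|+A/t$ on $\{0\le\psi\le A_2\sqrt t\}$. Then $R-\kappa+A'\Psi\ge0$ on this set and at $t=0$. The maximum principle gives the same inequality on the remaining region.
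\end{proof}

\begin{thebibliography}{99}

\bibitem{AFNP} G. Antonelli, M. Fogagnolo, S. Nardulli, M. Pozzetta, \emph{Positive mass and isoperimetry for continuous metrics with nonnegative scalar curvature}, arXiv:2403.15972.

\bibitem{Bam} R. Bamler, \emph{A Ricci flow proof of a result by Gromov on lower bounds for scalar curvature}, Math. Res. Lett. 23 (2016).

\bibitem{BS} R. Bott, R. Seeley, \emph{Some remarks on the paper of Callias}, Comm. Math. Phys. 62 (1978).

\bibitem{Bre} S. Brendle, \emph{Scalar curvature rigidity of convex polytopes}, Invent. Math. 235 (2024).

\bibitem{BG} P. Burkhardt-Guim, \emph{Pointwise lower scalar curvature bounds for $C^0$ metrics via regularizing Ricci flow}, Geom. Funct. Anal. 29 (2019).

\bibitem{Cal} C. Callias, \emph{Axial anomalies and index theorems on open spaces}, Comm. Math. Phys. 62 (1978).

\bibitem{CZ} B.-L. Chen, X.-P. Zhu, \emph{Uniqueness of the Ricci flow on complete noncompact manifolds}, J. Differential Geom. 74 (2006).

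\bibitem{Dor} J. R. Dorronsoro, \emph{A characterization of potential spaces}, Proc. Amer. Math. Soc. 95 (1985).

\bibitem{FGP} M. Fogagnolo, G. Gatti, A. Pluda, \emph{Scalar curvature, inverse mean curvature flow for continuous metrics and applications}, arXiv:2612.04138.

\bibitem{FJM} G. Friesecke, R. D. James, S. M\"uller, \emph{A theorem on geometric rigidity and the derivation of nonlinear plate theory from three-dimensional elasticity}, Comm. Pure Appl. Math. 55 (2002).

\bibitem{Gro14} M. Gromov, \emph{Dirac and Plateau billiards in domains with corners}, Cent. Eur. J. Math. 12 (2014).

\bibitem{Gro17} M. Gromov, \emph{A dozen problems, questions and conjectures about positive scalar curvature}, arXiv:1710.05946.

\bibitem{KL} H. Koch, T. Lamm, \emph{Geometric flows with rough initial data}, Asian J. Math. 16 (2012).

\bibitem{LLS} M.-C. Lee, F. Litzinger, M. Simon, \emph{Spaces with distributional scalar curvature bounded from below: optimal regularity and positive mass}, arXiv:2606.23272.

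\bibitem{LP} M. Lewicka, M. R. Pakzad, \emph{Scaling laws for non-Euclidean plates and the $W^{2,2}$ isometric immersions of Riemannian metrics}, ESAIM Control Optim. Calc. Var. 17 (2011).

\bibitem{MY} L. Mazurowski, X. Yao, \emph{A positive mass theorem for continuous metrics}, arXiv:2606.19123.

\bibitem{Sim} M. Simon, \emph{Deformation of $C^0$ Riemannian metrics in the direction of their Ricci curvature}, Comm. Anal. Geom. 10 (2002).

\bibitem{WW} C. Wang, Z. Wang, \emph{Distributional scalar curvature and small ball volumes}, arXiv:2611.39757.

\bibitem{WXY} J. Wang, Z. Xie, G. Yu, \emph{A proof of Gromov's cube inequality on scalar curvature}, J. Differential Geom. 128 (2024).

\bibitem{Wit} E. Witten, \emph{Supersymmetry and Morse theory}, J. Differential Geom. 17 (1982).

\bibitem{Zei} R. Zeidler, \emph{Band width estimates via the Dirac operator}, J. Differential Geom. 122 (2022).

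\end{thebibliography}

\end{document}
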